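\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\rd}{{\rm d}}
\newcommand{\dbar}{\bar{\rm d}}
\newcommand{\bE}{{\bf E}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bM}{{\bf M}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\sL}{{\sf L}}
\newcommand{\sa}{{\sf a}}
\newcommand{\sk}{{\sf k}}
\newcommand{\e}{\varepsilon}
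\newcommand{\om}{\omega}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\qed}{$\;\;\Box$\medskip}

\title{Quantum diffusion of the random Schr\"odinger evolution\\ on all time scales in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation on $\bR^3$ with a Poisson random potential, a smooth compactly supported obstacle profile and a small coupling constant $\lambda$. Erd\H os, Salmhofer and Yau derived a heat equation for the expected Wigner distribution at times $\lambda^{-2-\kappa}$ with $\kappa<1/370$. We prove that the same heat equation holds as $\lambda\to0$ on every time scale $t\gg\lambda^{-2}$. There is no upper bound on $t$ in terms of $\lambda$, so the approximation of the position density is uniform in time. We also prove that the absolutely continuous spectrum carries all but a vanishing part of any initial state.

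The proof is an induction on scales, in which an artificial absorption is exchanged for small Gaussian displacements of the obstacles. Regions where the estimates fail are compared with a resampled environment. The key estimate shows that such a region acts from the outside as a bounded scatterer, even if it contains a trap.
\end{abstract}

\section{Introduction}

A wave in a static disordered medium obeys a linear and reversible equation, and yet its intensity spreads like heat. The usual explanation treats successive collisions as independent. This cannot be literally true, since the wave returns to obstacles that it has met before, and in low dimensions the resulting interference stops the transport. In three dimensions returns are rare, and at weak disorder diffusion is expected to last forever.

Consider the Hamiltonian
\be\label{H}
H=H_0+\lambda V,\qquad H_0=-\tfrac12\Delta ,
\ee
with a stationary random potential $V$. The time between collisions is of order $\lambda^{-2}$. On this scale the Wigner distribution follows a linear Boltzmann equation, as shown by Spohn \cite{Sp} for short kinetic times and by Erd\H os and Yau \cite{EY} for all kinetic times. Erd\H os, Salmhofer and Yau \cite{ESY,ESY2} were the first to control a diverging number of collisions. For a Poisson potential in $d\ge3$ they obtained a heat equation at times $\lambda^{-2-\kappa}$, where $\kappa<1/370$ if $d=3$. Hern\'andez \cite{He} found another proof for small $\kappa$, which includes $d=2$. For the lattice Anderson model, Black, Drogin and Hern\'andez \cite{BDH} replaced Feynman graphs by self-consistent equations and reached $\kappa<2/9$ in $d=3$, in a time averaged sense.

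The lattice problem has since advanced much further. A preprint of OpenAI \cite{O} proves that the Anderson model with weak, uniformly distributed disorder has an interval of absolutely continuous spectrum in $d\ge3$. Yang and Yin \cite{YY} developed this method to prove delocalization and bulk universality on tori of polynomial size; their introduction surveys the related work. Gao \cite{G} has proposed a proof of diffusion at fixed disorder for the model and the energy interval of \cite{O}.

As far as we know, all results on the heat equation in the continuum require an upper bound on the time in terms of $\lambda$. The purpose of this paper is to remove that bound for the Poisson model of \cite{ESY} in three dimensions. Once the time is unrestricted, the particle meets every local configuration of obstacles, including large voids and cavities with thick walls. The lattice treatment of such regions uses that each site carries its own continuous random variable, which acts as a rank one perturbation. Neither property is available here. In particular, we allow all obstacles to be identical.

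\section{Statement of the main result}

\subsection{Notations}

We work in $\bR^3$ with $\hbar=m=1$, which differs from the units of \cite{ESY} by factors of $2\pi$. The potential is
\be\label{V}
V(z)=\sum_a v_aB(z-z_a)-\bE v\int B ,
\ee
where $\{z_a\}$ is a Poisson process of unit density and the real weights $v_a$ are i.i.d.\ and independent of it. The constant in \eqref{V} only shifts the energy. We assume that
\be\label{hyp}
0\ne B\in C_c^\infty(\bR^3)\mbox{ is real and radial},\qquad \bE v^2=1,\qquad \bE|v|^n<\infty\mbox{ for all }n .
\ee
Then $H$ is almost surely essentially self-adjoint \cite{KM}.

We write $P=-i\nabla$, $e(p)=p^2/2$, $\wh f(p)=\int e^{-ip\cdot z}f(z)\rd z$ and $\dbar p=(2\pi)^{-3}\rd p$. The Wigner transform and its rescaling are
$$
W_\psi(z,p)=\int e^{ip\cdot z'}\,\ov{\psi(z+z'/2)}\,\psi(z-z'/2)\,\rd z',\qquad W^\e_\psi(X,p)=\e^{-3}W_\psi(X/\e,p).
$$
The mean of $h$ over the sphere $e(p)=E$ is $\langle h\rangle_E$, and $\rho(E)=\pi\int\delta(e(p)-E)\dbar p$. The collision operator on this sphere and the diffusion constant are
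$$
\cL_Eh(p)=2\pi\!\int|\wh B(p-p')|^2\delta(e(p')-E)[h(p')-h(p)]\dbar p',\qquad
D_E=\tfrac13\langle p\cdot(-\cL_E)^{-1}p\rangle_E .
$$
Since $\wh B$ is radial and analytic, the collision kernel is positive almost everywhere. Hence $\cL_E$ has a spectral gap, locally uniformly in $E>0$.

\subsection{Main Theorem}

Let $t_\lambda$ be an arbitrary time scale beyond the kinetic one:
\be\label{scale}
\lim_{\lambda\to0}\lambda^2t_\lambda=\infty,\qquad \e=\lambda\,t_\lambda^{-1/2}.
\ee
The scaling of \cite{ESY} is the case $t_\lambda=\lambda^{-2-\kappa}$.

\begin{theorem}\label{main}
Assume \eqref{hyp} and \eqref{scale}. Let $\psi(t)=e^{-itH}\psi_0$ with $\psi_0\in L^2(\bR^3)$, let $\cO$ be a Schwartz function, and let $f$ solve
$$
\partial_Tf(T,X,E)=D_E\Delta_Xf(T,X,E),\qquad f(0,X,E)=\delta(X)\langle|\wh\psi_0|^2\rangle_E .
$$
Then
\be\label{limit}
\lim_{\lambda\to0}\iint\cO(X,p)\,\bE W^\e_{\psi(Tt_\lambda)}(X,p)\,\rd X\dbar p=\iint\cO(X,p)f(T,X,e(p))\,\rd X\dbar p .
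\ee
The limit is uniform on bounded intervals of $T\ge0$ if $\cO$ is radial in $p$, or if $|\wh\psi_0|$ is radial. In general it holds after integration against any function in $L^1(\rd T)$.
\end{theorem}

\begin{theorem}\label{ac}
Assume \eqref{hyp}, and let $P_{\rm ac}$ be the projection onto the absolutely continuous subspace of $H$. Then $\bE\|P_{\rm ac}\psi_0\|^2\to\|\psi_0\|^2$ as $\lambda\to0$, for every $\psi_0\in L^2$. In particular, for all small $\lambda$ the absolutely continuous spectrum is almost surely nonempty.
\end{theorem}

{\it Remark 1.} Since $t_\lambda$ is arbitrary, Theorem \ref{main} is uniform in time. For every $\kappa>0$, every $\psi_0$ and every Schwartz function $g$ it gives
$$
\lim_{\lambda\to0}\ \sup_{t\ge\lambda^{-2-\kappa}}\Big|\bE\!\int g\Big(\frac{\lambda z}{\sqrt t}\Big)|\psi(t,z)|^2\rd z-\int|\wh\psi_0(p)|^2\big(e^{D_{e(p)}\Delta}g\big)(0)\,\dbar p\Big|=0 .
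$$
Thus one may let $t\to\infty$ first and $\lambda\to0$ afterwards.

{\it Remark 2.} Unlike \cite{ESY}, we do not require any odd moment of $v$ to vanish, so $v\equiv1$ is allowed. In other respects \cite{ESY} is more general. It treats all $d\ge3$, Schwartz profiles and weights with $2d$ moments, and it needs no integration in $T>0$ when both $\cO$ and $|\wh\psi_0|$ are anisotropic. We have not obtained these extensions.

{\it Remark 3.} At fixed $\lambda$ one expects an exact heat equation as $t\to\infty$, with a corrected diffusion constant, and purely absolutely continuous spectrum in the bulk. We prove both only up to errors that vanish with $\lambda$.

\subsection{Strategy of the proof}

We first place all obstacles, but keep a small Gaussian displacement of their positions in reserve. The reserved randomness is represented by its self-energy, an absorbing operator of size $\eta$. Then we release the displacements gradually and lower $\eta$. The resolvent is nearly a martingale during this process, and its square is nearly the Green function of a diffusion with absorption. The fluctuations are small because this diffusion is transient.

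This scheme has several sources. Flows of the resolvent along characteristics come from random matrix theory \cite{SW,YaY}. The role of the fourth moment of a resolvent row, and the a priori bounds of Section \ref{sec:first}, are due to \cite{BDH}. The following elements appear for the lattice in \cite{O}, and are explained in part in \cite{YY}: the repeated solution of a self-consistent equation for the absorption; the control of both squares of the resolvent together with its fourth moment; the conductance network given by the Ward identity; and the removal of absorption from exceptional regions. The evolution of the network energy and the passage from the resolvent to a fixed time are also studied in \cite{G}. We use no theorem from these works.

Four further ingredients are needed in our setting.

(i) The absorption produced by displacements is a compact operator, so it has no positive lower bound. We replace this bound by an observability inequality, which is part of the induction.

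(ii) All information on diffusion is kept in one bilinear form. It solves a Riccati equation whose linearization is explicitly solvable.

(iii) We do not follow the flow through an exceptional region. We resample the region, run the flow to a much later scale, and only then restore the true obstacles. A small ball estimate shows that this has little effect outside the region.

(iv) Traps cannot hold much mass, because the rest of the system already exhausts the density of states.

Section \ref{sec:prep} contains the definitions and the deterministic estimates. In Section \ref{sec:main} we reduce both theorems to Theorem \ref{thm:res} on the resolvent. The first scale is treated in Section \ref{sec:first}, the flow in Section \ref{sec:flow}, and the induction in Section \ref{sec:ind}. Theorem \ref{thm:res} is proved in Section \ref{sec:res}.

\section{Preparations}\label{sec:prep}

\subsection{Parameters}

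Fix a compact interval $I\subset(0,\infty)$. All estimates are uniform in $E\in I$. Put $\gamma=10^{-5}$. We choose a small absolute constant $\mu>0$, then a large integer $A$, and set $N=200A$ and $n_0=NA$. Then we choose $\beta>0$ small, depending on $I$, $B$ and the law of $v$. Finally $\lambda$ is small. The scales are
\begin{gather*}
\eta_0=\lambda^{2+\beta},\qquad\eta_{k+1}=\eta_k^A,\qquad u_k=\eta_k/\lambda^2,\qquad b_k=u_k^{-\mu},\\
\delta_0=u_0^{\gamma/20},\qquad\delta_{k+1}=\delta_k^{3/2},\qquad\alpha_k=\delta_0+\dots+\delta_k\le2\delta_0 ,
\end{gather*}
and $L_k$ is the least power of two above $\eta_k^{-4}$. Note that $\delta_k\ge u_k^{\gamma/20}$.

Let $\Lambda=|\log\lambda|$. The letter $c$ denotes constants. The letter $C$ denotes quantities bounded by a fixed power of $\Lambda$, uniformly in $k$, and $\ell$ denotes a fixed power of $|\log\eta_k|$. Thus $\ell$ is smaller than any fixed positive power of $b_k$ or $1/\delta_k$. An exponent $O(1)$ is an absolute constant, independent of $\mu$ and $A$. At level $k$, a quantity is {\it negligible} if it is $O(\eta_k^n)$ for every $n$, uniformly in $k$. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $|\cdot|$ for the Hilbert--Schmidt norm and $\|\cdot\|$ for the operator norm.

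We use the noncommutative Burkholder inequality \cite{JX}. For a matrix martingale $Y$ starting at zero and $p\ge2$, it states in Schatten norms that
$$
\bE\|Y\|_p^p\le c_p\,\bE\Big[\|\langle Y^*,Y\rangle\|_{p/2}^{p/2}+\|\langle Y,Y^*\rangle\|_{p/2}^{p/2}+\sum\|\Delta Y\|_p^p\Big].
$$
The brackets are the predictable quadratic variations, and $c_p$ is independent of the dimension. It extends by approximation to Brownian and Poisson integrals with Hilbert--Schmidt values. Suppose that both brackets have norm at most $\sigma^2$ and trace at most $\eta_k^{-c}\sigma^2$, and that the jumps have norm at most $\sigma$. Taking $p$ large and using Doob's inequality, we get
\be\label{JX}
\sup_t\|Y_t\|\le\eta_k^{-c'}\sigma\quad\mbox{w.o.p., for every fixed }c'>0 .
\ee

\subsection{States}

Divide space into {\it cells} of side $\Lambda$, labelled by $x\in{\mathbb Z}^3$. Distances between cells are measured in the maximum norm of the labels. The torus $\bT_L$ has $L^3$ cells, where $L$ is a power of two. Let $Q_x$ be the cube of side $2\Lambda$ concentric with the cell $x$, and let $1_x$ be its indicator function. For an operator $Y$ we put $Y_{xy}=1_xY1_y$. Let $G^0$ be the kernel of $(H_0-E-i0)^{-1}$ on $\bR^3$, and let $\varrho^0=\im G^0$. These two kernels are only used inside single cubes.

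Choose $0<v_-<v_+$ such that $v_-\le|v|\le v_+$ has positive probability, and call an obstacle {\it movable} if its weight is in this range. Give each movable obstacle a unit circle $c_a(\vartheta)$ about the origin, with an independent Haar distributed orientation. If the angles $\vartheta_a$ are independent Gaussians of variance $u_0$, then moving $z_a$ to $z_a+c_a(\vartheta_a)$ preserves the law of $V$. When a variance $r_a$ is still in reserve, we represent the obstacle by
$$
B_a=v_a\,e^{r_a\partial_\vartheta^2/2}B(\cdot-z_a-c_a(\vartheta))\big|_{\vartheta=\vartheta_a},\qquad w_a=\partial_\vartheta B_a .
$$
If $\vartheta_a$ performs a Brownian motion and $r_a$ decreases by the variance used, then $\rd B_a=w_a\rd\vartheta_a$. We write $a\in x$ if $a$ is movable and $z_a$ lies in the cell $x$, and we set $\cS_xY=\sum_{a\in x}w_aYw_a$. This operator acts on $L^2(Q_x)$.

A {\it state} on $\bT_L$ consists of obstacles, angles, a number $\eta>0$ and weights $\phi_x\in[0,1]$. We regard $\phi$ also as a step function. Let $\Omega=\{\phi>0\}$. A cell is {\it active} if its distance from $\Omega^c$ is at least 5. Put $\eta_x=\eta\phi_x^2$ on active cells and $\eta_x=0$ elsewhere. The reserve of $a\in x$ is $r_a=\eta_x/\lambda^2$. The Hamiltonian $H$ of the state is \eqref{H} with the movable obstacles replaced by $B_a$. Indices of operator blocks always run over active cells. At level $k$ we always have $\eta_k^{3A}\le\eta\le2\eta_k$ and $1/\eta\le L\le\eta_k^{-9A}$.

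A {\it cluster} is a connected component of $\{\phi<1\}$, where cells within distance 100 are considered connected.

\begin{definition}
A state is {\bf $(\alpha,b)$-regular} if the following conditions hold.

{\rm(R1)} On $\Omega$ we have $\phi\ge1/b$, and adjacent values of $\phi$ differ by at most a factor 2. Every cluster has diameter at most $b$.

{\rm(R2)} Each cell of $\Omega$ has between $1$ and $\Lambda^4$ movable obstacles. The rest of $\lambda V$ has norm at most $1$ in $C^{n_0}(\Omega)$.

{\rm(R3)} If $\psi\in H^2$ and $(H-E)\psi$ is supported in $\Omega$, then
$$
\|\phi\psi\|\le(1+\alpha)\Lambda\,\cN(\psi)+b\|(H-E)\psi\|,\qquad\cN(\psi)^2=\sum_{x\ {\rm active}}\phi_x^2\,(\psi,(\cS_x\varrho^0)\psi).
$$
\end{definition}

In the rest of this section the state is regular, with $\alpha\le1$ and $b_k\le b\le Cb_k$.

A smooth function is {\it adapted} if it is constant on the 20-neighbourhood of each cluster. To adapt a function on the cells, replace it on the 30-neighbourhood of each cluster by one of its values there, and mollify. If its Lipschitz constant is $\epsilon$, the change and the resulting derivatives are bounded by $Cb\epsilon$. Positive weights are adapted through their logarithms. Indicator functions give adapted cutoffs with bounded derivatives. All cutoffs below are adapted. The gradient of an adapted $\varphi$ is supported where $\phi=1$ and the potential is bounded. Hence the interior elliptic estimate controls $[H,\varphi]\psi$ by $\psi$ and $(H-E)\psi$ on the nearby active cubes.

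\subsection{The self-energy and the diffusion form}

A {\it self-energy} is a family of symmetric kernels $S_x$ on $Q_x\times Q_x$ with $\im S_x\ge0$ and $|S_x-\cS_xG^0|\le\delta_0^{1/2}$. It defines
\begin{gather*}
\Sigma=\sum_x\eta_xS_x,\qquad\Gamma_x=\eta_x\im S_x,\qquad\Gamma=\sum_x\Gamma_x,\\
\cH=H-E-\Sigma,\qquad M=\cH^{-1},\qquad\varrho_x=\im M_{xx}.
\end{gather*}
The inverse exists by Lemma \ref{lem:apriori} below, and its kernel is symmetric. The {\it residual} is $\max_x|\cS_xM_{xx}-S_x|$, and $S$ is {\it self-consistent} if the residual vanishes. We shall monitor
$$
\varpi=\max_x\Big(|M_{xx}-G^0_{xx}|+\big|\tr(\varrho_x-\varrho^0_{xx})\big|\Big),\qquad\theta=\max_x\sum_y\eta_y|M_{xy}|^4 .
$$

For families of Hilbert--Schmidt kernels on the active cubes we use the bilinear pairing $\langle X,Y\rangle=\sum_x\iint X_xY_x$. Define
$$
(\cT X)_x=\sum_y\cT_{xy}X_y=\sum_yM_{xy}X_y\ov M_{yx},\qquad(\cT^+X)_x=\sum_yM_{xy}X_yM_{yx}.
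$$
We regard these as symmetric bilinear forms on the space with norm $\|X\|^2=\sum_x|X_x|^2/\eta_x$. For a function $f$ on all cells let $\Gamma_f=(f_x\Gamma_x)_x$. Put
$$
(\pi X)_x=\langle\varrho_x,X_x\rangle,\qquad m_x=\langle\varrho_x,\Gamma_x\rangle,\qquad p_{xy}=|\Gamma_x^{1/2}M_{xy}\Gamma_y^{1/2}|^2,
$$
all extended by zero to inactive cells. The Ward identity $M\Gamma M^*=\im M$ gives $\cT\Gamma_1=\varrho$ and $\sum_yp_{xy}=m_x$. Since $\tr(\varrho^0w_a\varrho^0w_a)\ge1/c$, we have $\eta_x/C\le m_x\le C\eta_x$ whenever $\varpi\le3\delta_0$.

Let $\sL=\nabla^*\sa\nabla$ be a lattice Laplacian on all cells. The constant symmetric matrix $\sa$ will always be within a factor 2 of
\be\label{a0}
\sa_0=\tfrac12\rho(E)\Lambda\lambda^{-2}D_E .
\ee
For a positive operator $K$ we write $\|f\|_K^2=\langle\bar f,Kf\rangle$. The diffusion approximation of $\cT$ is the form
$$
\langle X',\cT^\circ X\rangle=\langle\pi X',(m+\sL)^{-1}\pi X\rangle .
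$$
It also satisfies $\cT^\circ\Gamma_1=\varrho$. For pairs $\xi=(f,X)$, with seminorm $\|\xi\|^2=\|f\|_\sL^2+\|X\|^2$, define the error
\be\label{D}
\cD(\xi',\xi)=\langle X'+\Gamma_{f'},(\cT-\cT^\circ)(X+\Gamma_f)\rangle .
\ee
Only the gradient of $f$ enters $\|\xi\|$, so $\|\cD\|$ controls arbitrarily long wavelengths. By the Ward identity $\cD=\cB-\cB^\circ$, where
\begin{align}
\cB(\xi',\xi)&=\langle X'+\Gamma_{f'},\cT(X+\Gamma_f)\rangle-\langle\pi X',f\rangle-\langle f',\pi X\rangle-\langle f',mf\rangle\label{B1}\\
&=\sum_{x,y}\Big[\langle X'_x,\cT_{xy}X_y\rangle+(f_y-f_x)\langle X'_x,\cT_{xy}\Gamma_y\rangle\nonumber\\
&\qquad\qquad+(f'_x-f'_y)\langle\Gamma_x,\cT_{xy}X_y\rangle\Big]-\cE(f',f),\label{B2}\\
\cE(f',f)&=\tfrac12\sum_{x,y}p_{xy}(f'_x-f'_y)(f_x-f_y),\nonumber\\
\cB^\circ(\xi',\xi)&=\langle\pi X'-\sL f',(m+\sL)^{-1}(\pi X-\sL f)\rangle-\langle f',\sL f\rangle .\label{B0}
\end{align}
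Note that $\|\cB^\circ\|\le C$ if $\varpi\le3\delta_0$. The deterministic matrices $\sa_k$, $k\ge1$, in the next definition will be constructed in Section \ref{sec:ind}.

\begin{definition}
A state with $\eta=\eta_k$ is {\bf $k$-good} if it is $(\alpha_k,b_k)$-regular and has a self-consistent self-energy for which, with $\sa=\sa_k$,
$$
\varpi\le\alpha_k,\qquad\theta\le u_k^\gamma,\qquad\|\cT^+\|\le\delta_k,\qquad\|\cD\|\le\delta_k .
$$
It is {\bf almost $k$-good} if this holds with $\alpha_k+C\delta_k^2$, $Cb_k$, $Cu_k^\gamma$, $C\delta_k$ in place of $\alpha_k$, $b_k$, $u_k^\gamma$, $\delta_k$.
\end{definition}

We record two facts about lattice functions. Write $f=f^0+f^\sharp+f^\flat$, where $f^0$ is the mean and $f^\sharp$ contains the nonzero frequencies below $\eta^{1/3}$. Since $|q|^{-2}$ is integrable in three dimensions, the Schwarz inequality gives
\be\label{sob}
\|f^\sharp\|_\infty+\eta^{1/2}\|f^\flat\|_2\le C\eta^{1/6}\|f\|_\sL,\qquad|f^0|\le C\eta^{1/6}\|f\|_{m+\sL},\qquad\|f\|_\infty\le C\|f\|_{m+\sL}.
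\ee
For $f^0$ we used $\sum_xm_x\ge\eta L^3/(Cb^3)\ge1/\eta$. Next, suppose that $|Z_x|\le C$ and that the averages of $Z$ over a partition into blocks of side $r\le\eta^{-1/2}$ are at most $\epsilon$ in modulus. The Poincar\'e inequality on the blocks gives
\be\label{avg}
\Big|\eta\sum_xZ_xf_xf'_x\Big|\le C(\epsilon+r\eta^{1/2})\,\|f\|_{\eta+\nabla^*\nabla}\|f'\|_{\eta+\nabla^*\nabla}.
\ee

\subsection{Deterministic estimates}

Let $\bM$ be the block matrix with entries $\sqrt{\eta_x\eta_y}\,M_{xy}$. Let $\Pi_x$ be the projection of $L^2(Q_x)$ onto the first $n$ Neumann modes in each direction.

\begin{lemma}\label{lem:apriori}
For every self-energy the inverse $M$ exists, $\|\phi M\phi\|\le C/\eta$ and $\|\bM\|\le C$. If in addition $\varpi\le3\delta_0$, the following statements hold.

(i) We have $\eta|\phi M1_x|^2\le C$, and
\be\label{row}
\sum_y\eta_y|M_{xy}|^2\le C,\qquad\sum_y\eta_y|M_{xy}(1-\Pi_y)|^2\le C(n^{-2}+\eta).
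\ee

(ii) $|M_{xy}|$ and $(m+\sL)^{-1}_{xy}$ are negligible for $|x-y|\ge r=b^3/\eta$. Suppose that another regular state with a self-energy, possibly on another torus, agrees with the given one within distance $3r$ of $x$. Then the two operators $\phi M1_x$ differ negligibly in Hilbert--Schmidt norm.

(iii) If $\|\cB\|\le C$, then $|[f,\bM]|\le b^{O(1)}\|f\|_\sL$.
\end{lemma}

\pf Let $\varphi>0$ be adapted, with first and second derivatives bounded by $b^{-3/2}\varphi$. Let $\cH\psi=g$ be supported in $\Omega$. Apply (R3) to $\varphi\psi$. The commutators with $\varphi$, the term $\Sigma\psi$ and the replacement of $\cS_x\varrho^0$ by $\im S_x$ produce at most $C(b^{-1/2}+b\eta+\delta_0^{1/4})\|\phi\varphi\psi\|+Cb\|\varphi g\|$. We absorb the first part and obtain
\be\label{obs}
\eta\|\phi\varphi\psi\|^2\le C\sum_y\varphi(y)^2(\psi,\Gamma_y\psi)+C\eta b^2\|\varphi g\|^2 .
\ee
For $\varphi=1$ the sum equals $|\im(g,\psi)|$. If $g=0$, then $\psi$ vanishes on $\Omega$ and solves $(H-E)\psi=0$, so $\psi=0$ by unique continuation. Thus $M$ exists by the Fredholm alternative, and \eqref{obs} gives the two norm bounds.

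For $g\in L^2(Q_x)$ apply \eqref{obs} to $\psi'=Mg-\chi_xG^0g$. Here $\chi_x$ is an ordinary smooth bump that equals one near $Q_x$ and is supported within three cells of $x$. The maps $g\mapsto\chi_xG^0g$ and $g\mapsto\cH\psi'$ have Hilbert--Schmidt norm at most $C$. Summing over a basis gives, for any bounded $Y$,
\be\label{obsHS}
\eta|\phi\varphi M1_xY|^2\le C\sum_y\varphi(y)^2|\Gamma_y^{1/2}M_{yx}Y|^2+C\eta b^2\varphi(x)^2\|Y\|^2 .
\ee
For $\varphi=Y=1$ the sum is $\tr\varrho_x\le C$. The elliptic estimate gives the same bound for $\nabla\psi'$ on the active cubes. This proves (i).

For (ii), let $\varphi$ be the adapted version of $\exp(\eta b^{-2}|\cdot-x|)$ and write $\varphi\psi=M(\varphi g+[\cH,\varphi]\psi)$. The commutator has norm at most $C\eta b^{-1}(\|\phi\varphi\psi\|+\|\varphi g\|)$ and is absorbed by the norm bound. This is exponential decay at the rate $\eta/b^2$. To pass to Hilbert--Schmidt norms, use $(1-\chi)M1_x=-M[\cH,\chi]M1_x$ and (i), where $\chi$ is a cutoff equal to one near $x$. The comparison follows from $M'1_x=\chi M1_x-M'[\cH,\chi]M1_x$, with a cutoff at distance $2r$. By (R1) and the Poincar\'e inequality, $m+\sL\ge\eta/(Cb^3)$. Since $\|\sa\|\le C/\eta$, conjugation by an exponential gives the same decay for $(m+\sL)^{-1}$.

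For (iii), use \eqref{obsHS} with the weight $\exp(-|\cdot-y|/b^3)$. Then transpose, and use it again with a weight centred at $x$ and with $Y=\Gamma_{y'}^{1/2}$. The result is
$$
|\bM_{xy}|^2\le C\sum_{x',y'}e^{-(|x-x'|+|y-y'|)/b^3}p_{x'y'}+b^{O(1)}\eta^2e^{-|x-y|/b^3}.
$$
Multiply by $|f_x-f_y|^2$, insert $f_{x'}$ and $f_{y'}$, and sum. We obtain at most $b^{O(1)}(\cE(\bar f,f)+\|\nabla f\|^2)$. Finally, $\cE(\bar f,f)\le\|\cB\|\|f\|_\sL^2$. \qed

\begin{lemma}\label{lem:dyson}
Assume $\varpi\le3\delta_0$.

(i) If each $S_x$ changes by at most $\epsilon\le\delta_0^{1/2}$ in Hilbert--Schmidt norm, then $M_{xy}$, $\varpi$, $\theta^{1/4}$, $\cT^+$ and $\cB^\circ$ change by at most $C\epsilon$. If $\|\cB\|\le C$, then $\cB$ changes by at most $b^{O(1)}\epsilon$.

(ii) If $\|\cT^+\|\le\delta_0^{1/2}$ and the residual is $\epsilon\le\delta_0/b$, then there is a self-consistent self-energy within $b\epsilon$ of $S$.
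\end{lemma}

\pf (i) The identity $M'-M=M'(\Sigma'-\Sigma)M$ and Lemma \ref{lem:apriori} show that $\sum_y\eta_y|M'_{xy}-M_{xy}|^2\le C\epsilon^2$, and that $M'_{xy}-M_{xy}$ has trace norm at most $C\epsilon$. Together with the Schur test this proves the first statement.

Let $\sf X$ be the block diagonal matrix with entries $X_x/\eta_x$. Each term of \eqref{B2} is the trace of a product of two factors, one containing $\bM$ and one containing $\ov\bM$. Up to bounded multipliers $\im S$, conjugation and transposition, each factor is ${\sf X}\bM$ or $[f,\bM]$, or its primed version. We are free to attach $\xi$ to either matrix and $\xi'$ to the other. By Lemma \ref{lem:apriori},
\be\label{factors}
|{\sf X}\bM|+|[f,\bM]|\le b^{O(1)}\|\xi\| .
\ee
The block diagonal matrix $S'-S$ commutes with $f$, and $\bM'=\bM(1-(S'-S)\bM)^{-1}$. Hence both factors change by a relative amount $C\epsilon$.

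(ii) Iterate the map $S\mapsto(\cS_xM_{xx})_x$, which preserves symmetry and $\im S_x\ge0$. Near the given $S$, its Lipschitz constant in the maximum norm is at most $C$. In the norm $(\sum\eta_x|S_x|^2)^{1/2}$ it is at most $C\delta_0^{1/2}$, by the bound on $\cT^+$. The $j$-th increment is therefore at most $\epsilon\min\{C^j,\eta_k^{-c}(C\delta_0^{1/2})^j\}$ in the maximum norm. Since $\log C=O(\log\Lambda)$ and $|\log\delta_0|\ge\Lambda/c$, the sum over $j$ is at most $\epsilon\,\eta_k^{-c\log\Lambda/\Lambda}\le b\epsilon$. \qed

The next lemma is the source of the smallness of all fluctuations.

\begin{lemma}\label{lem:var}
Assume $\varpi\le3\delta_0$ and $\|\cB\|\le C$. For $a\in x$, let $K_a$ be the derivative of $\cB$ as $H$ moves in the direction $\sqrt{\eta_x}\,w_a$, with $\Sigma$ fixed. Then
$$
\sum_a\ \sup_{\|\xi'\|\le1}|K_a(\xi',\xi)|^2\le b^{O(1)}(\theta^{1/2}+\eta^{1/3})\|\xi\|^2 .
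$$
For $\cT$ and $\cT^+$ the corresponding bound is $C\theta^{1/2}$. It uses only $\|\bM\|\le C$, the first bound in \eqref{row}, and the boundedness of $w_a$ as an operator on $L^2(Q_x)$.
\end{lemma}

\pf Let $J_x$ be the projection onto the block $x$. The derivative of $\bM$ is $-\eta_x^{-1/2}\bM J_xw_aJ_x\bM$, and $|J_x\bM|^2\le C\eta_x$. In each term of \eqref{B2}, attach $\xi$ to the matrix that is not differentiated. This gives a matrix $Z$, independent of $\xi'$ and $a$, with $|Z|\le b^{O(1)}\|\xi\|$. Split $f'$ as in \eqref{sob}; its mean drops out. The contribution of $f'^\sharp$ is bounded by terms $C\eta^{1/6}|J_x\bM Z|$, whose squares sum to at most $C\eta^{1/3}|Z|^2$.

The contributions of $X'$ and $f'^\flat$ are bounded by terms $C\sum_yt_y|M_{xy}||(\bM Z)_{xy}|$, where $t_y=\eta_y^{-1/2}|X'_y|+\eta_y^{1/2}|f'^\flat_y|$ satisfies $\sum t_y^2\le C$. It remains to estimate
$$
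\sum_{x,y}|M_{xy}|^2|(\bM Z)_{xy}|^2 .
$$
The pairs with $|M_{xy}|\le\theta^{1/4}$ give at most $C\theta^{1/2}|Z|^2$. For the other pairs we use $|(\bM Z)_{xy}|^2\le C\eta_x|ZJ_y|^2$ and $|M_{xy}|^2\le\theta^{-1/2}|M_{xy}|^4$. Summing first over $x$ gives the same bound. \qed

\subsection{Passing to a larger torus}

\begin{lemma}\label{lem:glue}
Assume $\varpi\le3\delta_0$ and let $r=b^3/\eta$. If $|\cD(\xi',\xi)|\le\epsilon\|\xi'\|\|\xi\|$ for all pairs supported in a common cube of side $100r$, then $\|\cD\|\le C\epsilon$ up to a negligible error.
\end{lemma}

\pf Take a partition of unity $\chi_i$ on the cells at scale $r$, and let $c_i$ be the mean of $f$ on the support of $\chi_i$. Write
$$
\xi=\sum_i\xi_i+\sum_ic_i\chi_i,\qquad\xi_i=(\chi_i(f-c_i),\chi_iX),
$$
where we identify $\chi_i$ with $(\chi_i,0)$. By the Poincar\'e inequality, $\sum\|\xi_i\|^2$ and $\sum|c_i-c_j|^2\|\chi_j\|^2$ are at most $C\|\xi\|^2$, where the second sum runs over nearby indices. The form $\cD$ is symmetric, vanishes on $(1,0)$, and has range $r$ up to negligible errors. Therefore
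\begin{gather*}
\cD\Big(\xi'_i,\sum_jc_j\chi_j\Big)=\sum_j(c_j-c_i)\cD(\xi'_i,\chi_j),\\
\cD\Big(\sum_ic'_i\chi_i,\sum_jc_j\chi_j\Big)=-\tfrac12\sum_{i,j}(c'_i-c'_j)(c_i-c_j)\cD(\chi_i,\chi_j).
\end{gather*}
Only nearby indices matter here and in $\cD(\xi'_i,\xi_j)$. The Schwarz inequality completes the proof. \qed

\begin{lemma}\label{lem:window}
Suppose that, within distance $L_k/4$ of every cell, a state on $\bT_L$ agrees with some $k$-good state on $\bT_{L_k}$. Then it is almost $k$-good.
\end{lemma}

\pf Conditions (R1) and (R2) are local. For (R3), take adapted functions with $\sum\chi_i^2=1$ at scale $L_k/100$, apply (R3) to each $\chi_i\psi$, and sum the squares. The relative error is at most $Cb^2/L_k$.

We next compare the self-energies $S$ and $S'$ of two good states that agree on a cube of side at least $L_k/4$. Let $S''$ be the self-energy on the first torus that equals $S'$ on the cube and $S$ elsewhere. At distance $3r$ from the boundary of the cube, Lemma \ref{lem:apriori}(ii) gives
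$$
S_x-S'_x=\cS_x\big(M(\Sigma-\Sigma'')M''\big)
$$
up to a negligible error. In the norm $(\sum\eta_x|S_x|^2)^{1/2}$, the right side is a linear function of $S-S''$ of norm at most $C\delta_0\le1/2$. Iterating over nested cubes, we find that $S-S'$ is negligible in the central half of the cube.

Now define $S_x$ on $\bT_L$ from the good state assigned to $x$. By Lemma \ref{lem:apriori}(ii), the resulting $M$ agrees locally with those of the good states, up to negligible errors. This gives the bounds on $\varpi$ and $\theta$, and a negligible residual. The bound on $\cT^+$ follows by cutting $X$ into cubes of side $r$, and the bound on $\cD$ follows from Lemma \ref{lem:glue}. Lemma \ref{lem:dyson} removes the residual. \qed

\section{Proof of the Main Theorem}\label{sec:main}

Let $\tau$ be the expected trace per unit volume. Let $L^2(\tau)$ be the Hilbert space of translation covariant random operators with norm $\|Y\|_\tau^2=\tau(Y^*Y)$. Fourier multipliers satisfy $\tau(h(P))=\int h\,\dbar p$. We write $Y_q=e^{-iq\cdot z}Ye^{iq\cdot z}$. The following theorem concerns the original operator \eqref{H} on $\bR^3$.

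\begin{theorem}[Diffusion pole of the resolvent]\label{thm:res}
Let $\om=\om(\lambda)>0$ satisfy $\om/\lambda^2\to0$, and let $G=(H-E-i\om)^{-1}$. Let $q=\lambda\sqrt{2\om}\,\sk$ with $\sk$ fixed, and let $h,h'$ be Fourier transforms of functions in $C_c^\infty$. Then, as $\lambda\to0$,
\be\label{pole}
\om\,\tau\big(h'(P)G_q^*h(P)G\big)\longrightarrow\frac{\rho(E)\langle h'\rangle_E\langle h\rangle_E}{1+D_E\sk^2}\qquad\mbox{in }L^1(I,\rd E).
\ee
If $\om\le\lambda^3$ and $1_\Box$ is the indicator of a cell, then for a suitable power $C$ of $\Lambda$,
\be\label{ui}
\int_I\bE\big(\Lambda^{-3}\tr(1_\Box\im G\,1_\Box)-C\big)_+\rd E\longrightarrow0 .
\ee
\end{theorem}

We shall use a few elementary facts. The resolvent identity gives $\|(H-i)^{-1}-(H_0-i)^{-1}\|_\tau\le c\lambda$. Hence the density of states converges weakly to $\pi^{-1}\rho(E)\rd E$ and integrates $(1+E^2)^{-1}$ uniformly. Likewise, the spectral measure of $h(P)$ for multiplication by $H$ on $L^2(\tau)$ converges weakly to the one for $H_0$. The limits have no atoms. The same facts hold on tori whose size tends to infinity.

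\medskip\noindent{\it Proof of Theorem \ref{main} using Theorem \ref{thm:res}.}
Fix $\sk$, put $q=\e\sk$, and consider the unitary group $U(t)Y=e^{itH_q}Ye^{-itH}$ on $L^2(\tau)$. For $h,h'\in L^2$ let
$$
F_\lambda(T)=\tau\big(h'(P)\,U(Tt_\lambda)h(P)\big),\qquad F(T)=\frac1\pi\int_0^\infty\rho(E)\langle h'\rangle_E\langle h\rangle_E\,e^{-TD_E\sk^2}\rd E .
$$
For $s>0$ and $\om=s/(2t_\lambda)$, Plancherel's theorem gives
$$
s\int_0^\infty e^{-sT}F_\lambda(T)\rd T=\frac\om\pi\int_\bR\tau\big(h'(P)G_q^*h(P)G\big)\rd E .
$$
By the Schwarz inequality, the energies outside $I$ contribute in the limit at most $\|h'\|\,\|h\,1(e\notin I)\|$. Apply \eqref{pole} with $\sk/\sqrt s$ and let $I$ exhaust $(0,\infty)$. We find that the Laplace transform of $F_\lambda$ converges to that of $F$. Since $|F_\lambda|\le\|h\|\|h'\|$, this extends to all $h,h'\in L^2$, and $F_\lambda\to F$ against every function in $L^1(\rd T)$.

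Suppose that $h$ is radial, and take $h'=\bar h$. Then $F_\lambda$ is the Fourier transform of a positive measure $\nu_\lambda$, and $F_\lambda(0)=F(0)$. Hence
$$
\int\frac{x^2}{s^2+x^2}\,\rd\nu_\lambda(x)\longrightarrow F(0)-s\int_0^\infty e^{-sT}F(T)\rd T ,
$$
which is small for large $s$. Thus the measures $\nu_\lambda$ are tight as $\lambda\to0$, and the curves $T\mapsto U(Tt_\lambda)h(P)$ are equicontinuous in $L^2(\tau)$. It follows that $F_\lambda$ is equicontinuous as soon as one of $h,h'$ is radial. In that case $F_\lambda\to F$ locally uniformly.

Both sides of \eqref{limit} are continuous in $\psi_0\in L^2$, uniformly in $\lambda$ and $T$. By truncation we may therefore assume that $\wh\psi_0$ is bounded with compact support. Let $\wh\cO$ be the Fourier transform in $X$. The expectation of a covariant operator is a Fourier multiplier. Hence the left side of \eqref{limit} equals $\int F_\lambda(T)\dbar\sk$, with
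$$
h(p)=\wh\cO(\sk,p+q/2),\qquad h'(p)=\ov{\wh\psi_0(p+q)}\,\wh\psi_0(p).
$$
These converge in $L^2$ to $\wh\cO(\sk,\cdot)$ and $|\wh\psi_0|^2$. Dominated convergence in $\sk$ completes the proof. \qed

\noindent{\it Proof of Theorem \ref{ac} using Theorem \ref{thm:res}.}
If a positive measure has Poisson integrals $g_\om$, then its singular part gives the interior $I^\circ$ of $I$ a mass at most $\liminf_{\om\to0}\int_I(g_\om-C)_+$, for any $C$. Since $\om(\lambda)$ is arbitrary, \eqref{ui} is uniform in $\om\le\lambda^3$. By Fatou's lemma, the singular spectral projection $P_s$ of $H$ in $I^\circ$ satisfies $\tau(P_s)\to0$. For bounded $\wh\psi_0$ we get $\bE\|P_s\psi_0\|^2\le\|\wh\psi_0\|_\infty^2\tau(P_s)\to0$. The expected spectral mass of $\psi_0$ outside $I^\circ$ converges to the one for $H_0$, which is small for large $I$. General $\psi_0$ follow by approximation, and the last statement follows by ergodicity. \qed

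\section{The first scale}\label{sec:first}

The {\it initial state} has Poisson obstacles, $\vartheta_a=0$, $\phi=1$ and $\eta=\eta_0$. In this section $V$ is either its potential or the periodic version of \eqref{V}, and $\lambda^{-4}\le L\le\lambda^{-20}$. In both cases $V$ is a centred Poisson sum with a radial covariance. The two covariances differ by $O(u_0)$, and so do the corresponding $\cL_E$ and $D_E$; we use the ones that belong to $V$. The symbol $\lesssim$ denotes a bound up to a factor $\lambda^{-c\beta}$, with $c$ independent of $\beta$. Weights above $\lambda^{-\beta}$ are absent w.o.p., and discarding them changes the mean and covariance negligibly.

Put $F=|H_0-E-i\lambda^{2-\beta}|^{-1/2}$. For a kernel $X$ supported in $|z-z'|\le4\Lambda$, let
$$
\check X(q,p)=\iint X(z,z')e^{-i(p+q/2)\cdot z+i(p-q/2)\cdot z'}\rd z\rd z' .
$$

\begin{proposition}\label{prop:kin}
Let $|\zeta|\le\lambda^2$, $\om=\im\zeta\ge\lambda^{2+2\beta}$ and $G=(H-E-\zeta)^{-1}$. Then w.o.p.
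\be\label{struct}
G=FUF,\qquad G1_x=Y_x+FZ_x,\qquad\|U\|+|Y_x|+|Z_x|\lesssim1,\qquad\sum_y|G_{xy}|^4\lesssim1,
\ee
and $\varpi\lesssim\lambda$, where $\varpi$ is computed with $G$. Moreover, for all kernels $X,X'$ as above, up to errors $\lesssim\lambda^{-3/2}|X||X'|$, we have $\tr(X'^*GXG)=0$ and
\be\label{boltz}
\tr(X'^*GXG^*)=\frac{2\rho(E)}{|\bT_L|}\sum_{|q|\le\lambda^{3/2}}\Big\langle\ov{\check X'(q,\cdot)}\,\big(2\om+iq\cdot p-\lambda^2\cL_E\big)^{-1}\check X(q,\cdot)\Big\rangle_E .
\ee
\end{proposition}

\pf Let $\cC$ multiply a kernel by the covariance of $V$. Then $\cC G^0$ is a bounded, Lipschitz, radial Fourier multiplier. Let $\Theta$ be its value on the energy shell; $2\,\im\Theta$ is the total collision rate. Raise the Poisson intensity $t$ from 0 to 1, and put
$$
G_t=(H_0+\lambda V_t-E-\zeta_t)^{-1},\qquad\zeta_t=\zeta+(1-t)\lambda^2\Theta .
$$
The kernels of $G_0$ and $F^2$ are negligible beyond distance $\lambda^{-3}$, so estimates for them may be taken from $\bR^3$.

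{\it A priori bounds.} We have $\|F\|^2\le\lambda^{\beta-2}$ and $\|F1_x\|\le C$. The martingale $\lambda FV_tF$ has quadratic variation at most $C\lambda^\beta$ and jumps $\lesssim\lambda$. By \eqref{JX} its norm stays below $1/2$. The Born series gives the first representation in \eqref{struct} for $G'=(H_0+\lambda V_t-E-i\lambda^{2-\beta})^{-1}$. It passes to $G_t$ through
$$
G_t=G'+\sigma G'^2+\sigma^2G'G_tG',\qquad\sigma=\zeta_t-i\lambda^{2-\beta}.
$$
Let $\chi$ be a smooth compactly supported function of $P$ that equals one near the energy shell, and put $Y_x=(H_0-E-\zeta_t)^{-1}(1-\chi)1_x$. Then $G_t1_x=Y_x+G_t(\chi1_x-\lambda V_tY_x)$, which gives the second representation. The Stein--Tomas theorem \cite{T} states that $\delta(H_0-E')$ is bounded from $L^{4/3}(\bR^3)$ to $L^4(\bR^3)$, locally uniformly in $E'>0$. Together with the Sobolev inequality it gives $\|F\|_{2\to4}\le C$. The last bound in \eqref{struct} follows from Minkowski's inequality, applied to a singular value decomposition of $Z_x$.

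{\it The diagonal.} Adding an obstacle with potential $W$ changes $G_t$ by $-G_tTG_t$. Here $T=W-WG_tW+\cdots$ is supported on the obstacle, and the omitted terms are $\lesssim\lambda^3$. Up to these terms, the drift of $G_t$ is
$$
\lambda^2G_t(\cC G_t-\cC G^0)G_t+\lambda^2G_t(\cC G^0-\Theta)G_t .
$$
The multiplier $F^2(\cC G^0-\Theta)$ is bounded, so the second term contributes $\lesssim\lambda^2$ to $\varpi$. The omitted terms and the martingale contribute $\lesssim\lambda$, by \eqref{struct} and \eqref{JX}.

For the first term, measure $\varpi$ at first on cubes of a fixed size that depends only on $B$. As long as $\varpi\le1$, the Ward identity bounds the contribution of this term by $c\varpi\lambda^2/\im\zeta_t$, with a true constant $c$. Since
\be\label{gron}
\exp\int_0^1\frac{c\lambda^2}{\im\zeta_t}\,\rd t\lesssim1,
\ee
Gronwall's inequality gives $\varpi\lesssim\lambda$. Inserting this into the equation gives the same bound on the cubes $Q_x$.

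{\it Products of two resolvents.} Let $\cT_tX=G_tXG_t^*$, considered as a form on kernels of range $4\Lambda$. Apply Lemma \ref{lem:var} with $\eta_x=\lambda^2$, with $T/\lambda$ in place of $w_a$, and with $\theta\lesssim\lambda^2$. It shows that the part of the jumps of $\lambda^2\cT_t$ that is linear in $T$ has quadratic variation $\lesssim\lambda$. By \eqref{struct}, each such jump has norm $\lesssim\lambda$. The part that is quadratic in $T$ has norm $\lesssim\lambda^4$ and, by the Schur test, quadratic variation $\lesssim\lambda^4$. The drift of $G_t$ contributes $\lesssim\lambda$, again by the Schur test. Hence $\cT_t$ solves
\be\label{ric0}
\partial_t\cT_t=\lambda^2\cT_t\cC\cT_t
\ee
in integrated form, up to an error $\lesssim\lambda^{-3/2}$. The same holds for $X\mapsto G_tXG_t$.

The right side of \eqref{boltz}, with $\im\zeta_t$ in place of $\om$ and $t\cL_E$ in place of $\cL_E$, solves \eqref{ric0} exactly. We compare the initial values. The operator $\cT_0$ multiplies $\check X$ by
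$$
(e(p+q/2)-E-\zeta_0)^{-1}(e(p-q/2)-E-\bar\zeta_0)^{-1}.
$$
The $C^1$ norm of $\check X(q,\cdot)$ is at most $C$ times its $L^2$ norm. For $|q|>\lambda^{3/2}$, integration in polar coordinates bounds the $p$-integral of the absolute value by $C\lambda^{-3/2}$, as in \cite[Appendix A]{ESY}. For $|q|\le\lambda^{3/2}$, the region $|e(p)-E|>\lambda$ contributes at most $C/\lambda$. In the remaining region we evaluate the symbols, the Jacobian and $q\cdot p$ on the shell, with a relative error $C\lambda^{1/2}$. The energy integral is then $2\pi(2\,\im\zeta_0+iq\cdot p)^{-1}+O(1/\lambda)$. Without the complex conjugation both poles lie on the same side, and the integral is $O(1/\lambda)$.

Both solutions of \eqref{ric0} have norm at most $c/\im\zeta_t$ on kernels of fixed range. Gronwall's inequality and \eqref{gron} therefore prove the claim for such kernels. Since $\cC$ produces only such kernels, the equation extends the claim to range $4\Lambda$, one argument at a time. \qed

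\begin{lemma}\label{lem:hydro}
Let $\Pi_0$ be the projection onto the constants on the energy shell. For small $u>0$ and $k\in\bR^3$ let
$$
K=2u(2u+ik\cdot p-\cL_E)^{-1}-\frac{2u}{2u+D_Ek^2}\,\Pi_0 .
$$
Then $\|K\|\le cu^{1/3}$, $\|K1\|+\|K^*1\|\le cu^{1/3}|k|/\sqrt u$ and $|(1,K1)|\le cu^{1/3}k^2/u$.
\end{lemma}

\pf Let $|k|\le u^{1/3}$. The operator to be inverted has a bounded inverse on the complement of the constants, and its off-diagonal blocks are $O(|k|)$. Its Schur complement on the constants is $2u+D_Ek^2(1+O(|k|+u))$. The block inversion formula gives all three bounds.

For $|k|>u^{1/3}$ it suffices to prove the first bound. Let $(2u+ik\cdot p-\cL_E)h=g$ and $h_\perp=(1-\Pi_0)h$. The spectral gap gives $\|h_\perp\|^2\le c\|g\|\|h\|$. Testing the equation with $k\cdot p/|k|$ gives $|k|\|\Pi_0h\|\le c(1+|k|)\|h_\perp\|+c\|g\|$. Hence $\|h\|\le c(1+k^{-2})\|g\|$, and both terms of $K$ are $O(u^{1/3})$. \qed

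\begin{proposition}\label{prop:init}
The initial state on $\bT_{L_0}$ is $0$-good w.o.p.
\end{proposition}

\pf Condition (R1) is trivial, and (R2) follows from the Poisson tails. The mean of $\sum_x\cS_xG^0$ is a radial Lipschitz multiplier. Let $\Theta_1$ be its value on the shell, so that $\im\Theta_1\ge1/c$. Let $\Pi$ be the projection onto $|H_0-E|\le b_0^{-1/2}$. Each $\Pi w_a\varrho^0w_a\Pi$ has norm at most $cb_0^{-1/2}$. By \eqref{JX}, their sum is within $b_0^{-1/8}$ of its mean. Thus $\|\Pi\psi\|\le c\,\cN(\Pi\psi)$. Together with $\|(1-\Pi)\psi\|\le b_0^{1/2}(\|(H-E)\psi\|+\lambda^{1/2}\|\psi\|)$, this proves (R3).

Take $S_x=\cS_xG^0$ and $\zeta=\eta_0\Theta_1$. Again by \eqref{JX}, $\|F(\Sigma-\zeta)F\|\lesssim\lambda$. By \eqref{struct} and the resolvent expansion, $(M-G)1_x=FZ'_x$ with $|Z'_x|\lesssim\lambda$, and $(M-G)_{xx}$ has trace norm $\lesssim\lambda$. Hence Proposition \ref{prop:kin} holds for $M$. In particular, $\varpi$, $\theta$, $\|\cT^+\|$ and the residual are at most $\lambda^{1/3}$.

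To estimate $\cD$, we may assume by Lemma \ref{lem:glue} that both pairs are supported in a cube of side $100b_0^3/\eta_0$. Then $\|X+\Gamma_f\|\lesssim\|\xi\|$, so errors of order $\lambda^{1/4}$ in $\cT$ and $\cT^\circ$ are harmless. The numbers $\langle\varrho^0,\Gamma_x\rangle$ are i.i.d.\ with mean $\om\rho\Lambda^3$. The functions $\check\Gamma_x(0,\cdot)$ on the shell are i.i.d.\ with the constant mean $\om\Lambda^3$. Apply \eqref{avg} with blocks of side about $\lambda^{-1/2}$. It allows us to replace $m$ by $\om\rho\Lambda^3$ in $\cT^\circ$. For $|q|\le\lambda^{3/2}$, it allows us to replace the symbol of $\sum f_x\Gamma_x$ by $\om\Lambda^3\sum_xf_xe^{-i\Lambda q\cdot x}$, which is independent of $p$. Larger $q$ contribute $\lesssim\lambda$ to $\cT^\circ$.

By the choice \eqref{a0}, $\cT^\circ$ is now given by \eqref{boltz} with the inverse replaced by $(2\om+\lambda^{-2}D_Eq^2)^{-1}\Pi_0$. Apply Lemma \ref{lem:hydro} with $u=\om/\lambda^2$ and $k=q/\lambda^2$. Its three bounds correspond to the terms with no, one and two factors $f$. They give $\|\cD\|\le Cu_0^{1/3}$. Finally, Lemma \ref{lem:dyson} makes the self-energy self-consistent. \qed

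\section{Releasing the displacements}\label{sec:flow}

We keep $\phi$ fixed, put $\eta(s)=e^{-s}\eta(0)$, and let $\rd\vartheta_a=\lambda^{-1}\sqrt{\eta_x(s)}\,\rd W_a$ for $a\in x$, with independent Brownian motions $W_a$. Then
\be\label{dH}
\rd H=\sum_x\sum_{a\in x}\sqrt{\eta_x}\,w_a\,\rd W_a .
\ee
In this section $\delta=\delta_k$, $\sa=\sa_k$ and $\bar\theta(s)=Cu_k^\gamma e^{-s/5}$.

\begin{proposition}\label{prop:flow}
Start from an almost $k$-good state, and let $s_*\ge1$ be such that $\eta=\eta(s_*)\ge\max(\eta_k^{3A},1/L)$. Then w.o.p.\ the state at time $s_*$ is $(\alpha_k+C\delta^2,Cb_k)$-regular and has a self-consistent self-energy with
\begin{gather}
\varpi\le\alpha_k+C\delta^2,\quad\theta\le\bar\theta(s_*),\quad\|\cT^+\|\le C\delta e^{-s_*}+\delta^{7/4},\quad\|\cD\|\le C\delta,\label{out}\\
|M_{xy}|\le L_k\big((1+|x-y|)^{-1/20}+\eta^{1/10}\big).\label{decay}
\end{gather}
Moreover, let $\xi,\xi'$ have norm at most one, let $g=(m+\sL)^{-1}(mf+\pi X)$, and define $g'$ similarly. If $\cE_0$ is the form $\cE$ at time zero, then
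\be\label{lin}
\cD(\xi',\xi)=\langle g',\sL g\rangle-\cE_0(g',g)+O(\delta^{7/4}+Ce^{-s_*/2}).
\ee
\end{proposition}

\pf Put $u=\eta(s)/\lambda^2$ and note that $\bar\theta\ge u^{1/5}$. After time $s$, the angles change by at most $\ell u^{1/2}$ w.o.p. The same is then true for the $w_a$, and the potential changes by at most $\ell\eta_x^{1/2}$ on $Q_x$. These changes are absorbed in (R3), so the state stays regular.

Divide $[0,s_*]$ into at most $\ell$ steps of equal length $h$, where $1/h$ is comparable to a large power of $\Lambda$. During a step we keep $S$ fixed. At its end we restore self-consistency by Lemma \ref{lem:dyson}. We stop the process if one of the bounds
\be\label{boot}
\varpi\le3\delta_0,\qquad\theta\le2\bar\theta,\qquad\|\cT^+\|+\|\cD\|\le\delta^{9/10}
\ee
fails. We shall prove strictly better bounds up to the stopping time, including the jumps at the ends of the steps. Hence w.o.p.\ the process is never stopped.

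{\it Step 1. The entries.} During a step, It\^o's formula gives
\be\label{dM}
\rd M=-\sum_x\sum_{a\in x}\sqrt{\eta_x}\,Mw_aM\,\rd W_a+\sum_x\eta_xM(\cS_xM_{xx}-S_x)M\,\rd s .
\ee
The quadratic variation of $M_{xy}$ grows at a rate at most $Cj_{xy}$, where
$$
j_{xy}=\sum_{x'}\eta_{x'}|M_{xx'}|^2|M_{x'y}|^2\le\theta .
$$
The same bound holds for $\tr\varrho_x$. Continuous martingales in a Hilbert space have dimension free Gaussian tails \cite{KS}. Taking a union over dyadic values of the quadratic variation, we find that w.o.p.\ the squared norm of the martingale part of $M_{xy}$ is at most $\ell\int j_{xy}\rd s$ on each step, up to a negligible error.

By \eqref{row}, the drift of $M_{xy}$ is at most $C$ times the residual. Since $Ch\le1$, Gronwall's inequality keeps the residual below $\ell\bar\theta^{1/2}$. The correction of $S$ at the end of the step is at most $\ell b\bar\theta^{1/2}$. Consequently the total change of $M_{xy}$ and of $\tr\varrho_x$ after time $s$ is at most
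\be\label{incr}
\ell b\,\bar\theta(s)^{1/2}\le\delta^4e^{-s/10}.
\ee
This proves the bound on $\varpi$. If $|x-y|\ge\eta_k^{-2}$, choose $s$ with $\eta(s)=\max(|x-y|^{-1/2},\eta(s_*))$. Then $M_{xy}$ is negligible at time $s$, and \eqref{incr} gives \eqref{decay}. For smaller distances we use that $|M_{xy}|\le1/\eta_k$ at time zero, by \eqref{row}.

{\it Step 2. The fourth moment.} We claim that
\be\label{nash}
\sum_y\eta_yj_{xy}^2\le C(\delta^{2/5}\theta+\eta^{1/3}).
\ee
Fix $x$ and put $t_{x'}=|M_{xx'}|^2$. Then $\sum\eta_{x'}t_{x'}\le C$ and $\sum\eta_{x'}t_{x'}^2\le\theta$. Replace $M_{x'y}$ by $\Pi_{x'}M_{x'y}\Pi_y$, with $n=\lceil\delta^{-1/5}\rceil$. By \eqref{row} and the Schur test, this changes $j_{x\cdot}$ by at most $C\delta^{1/5}\theta^{1/2}$ in $\ell^2(\eta_y)$.

What remains is $\langle\Pi_y,(\cT X)_y\rangle$ with $X_{x'}=\eta_{x'}t_{x'}\Pi_{x'}$. Replacing $\cT$ by $\cT^\circ$ costs at most $n^3\delta^{9/10}\theta^{1/2}$. The term with $\cT^\circ$ has norm at most
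$$
C\|(m+\sL)^{-1}\pi X\|_m\le C\sup_{\|f\|_{m+\sL}\le1}|\langle\pi X,f\rangle|\le C\eta^{1/6},
$$
by \eqref{sob} and $|(\pi X)_{x'}|\le C\eta_{x'}t_{x'}$. This proves \eqref{nash}.

By Step 1 and Minkowski's inequality, the martingale adds at most $\ell\delta^{1/10}\bar\theta^{1/4}$ to $\theta^{1/4}$ in one step. The drift and the final correction add at most $\ell b\bar\theta^{1/2}$, which is smaller. The decrease of the weights $\eta_y$ multiplies $\theta^{1/4}$ by $e^{-h/4}$, whereas $\bar\theta^{1/4}$ is multiplied only by $e^{-h/20}$. Thus $\theta\le\bar\theta$ at the end of each step, and $\theta<2\bar\theta$ in between.

{\it Step 3. The two forms.} By Lemma \ref{lem:var} and \eqref{JX}, the martingale parts of $\cB$ and $\cT^+$ on one step have norm at most $b^{O(1)}u_k^{\gamma/4}\le\delta^4$. The forms are symmetric, so the lemma bounds both brackets; their traces are polynomially bounded. The proof of Lemma \ref{lem:dyson}(i) gives the same bound for the effect of the drift in \eqref{dM} and of the final correction. It also allows us to replace $\partial_s\Gamma_x=-\Gamma_x$ by $-\eta_x\cS_x\varrho_x$ in \eqref{B2}.

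The remaining It\^o term is $\partial_s\cT=\cT\,\eta\cS\,\cT$, where $\eta\cS$ acts as $\eta_x\cS_x$ on the block $x$. With these two derivatives, $\varrho=\cT\Gamma_1$ is constant. Therefore \eqref{B1} gives
\be\label{ric}
\partial_s\cB(\xi',\xi)=\langle Y(\xi'),\eta\cS\,Y(\xi)\rangle,\qquad Y(\xi)=\cT(X+\Gamma_f)-f\varrho .
\ee
This holds in integrated form, uniformly on each step, with an error $C\delta^4$. Similarly $\partial_s\cT^+=\cT^+\eta\cS\,\cT^+$. The norm of a fixed form in $X,X'$ decreases like $e^{-s}$, so the bound on $\cT^+$ follows from \eqref{boot}.

By \eqref{incr}, we may compute $\cB^\circ$ with $\pi$ fixed at its initial value and with $m(s)=e^{-s}m(0)$, at a cost $C\delta^4$. Put $g_s(\xi)=(m(s)+\sL)^{-1}(\pi X-\sL f)$. Then \eqref{B0} gives
$$
\partial_s\cB^\circ(\xi',\xi)=\langle g_s(\xi'),m\,g_s(\xi)\rangle,\qquad\langle X',Y(\xi)-g_s(\xi)\varrho\rangle=\cD((0,X'),\xi).
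$$
By \eqref{D}, the pairs $(0,\Gamma_f)$ and $(f,0)$ are interchangeable as arguments of $\cD$. Subtracting from \eqref{ric}, we obtain
$$
\partial_s\cD(\xi',\xi)=\cD\big((g_s(\xi'),0),\xi\big)+\cD\big(\xi',(g_s(\xi),0)\big)+O(C\delta^{9/5})\|\xi'\|\|\xi\| .
$$

The linear terms cancel along curves $\xi_s=(f_s,X)$ with $\partial_sf_s=-g_s(\xi_s)$. The curve that ends at $\xi=(f,X)$ is
$$
f_s=g-e^{s-s_*}g_*,\qquad g_*=g_{s_*}(\xi),\qquad g=f+g_* .
$$
Indeed, $\pi X-\sL g=m(s_*)g_*$, and hence $\pi X-\sL f_s=(m(s)+\sL)e^{s-s_*}g_*$. The norms of $\xi_s$ and $\partial_s\xi_s$ at time $s$ are at most $C\|\xi\|$. We integrate along the two curves and treat the errors in \eqref{ric} by integration by parts. For pairs of norm at most one this yields
$$
\cD_{s_*}(\xi',\xi)=\cD_0(\xi'_0,\xi_0)+O(\ell\delta^{9/5}).
$$
The same argument applies at every earlier time. Thus $\|\cD\|\le C\delta$, which closes the bootstrap.

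Finally, in the norms at time zero, $\|\xi_0-(g,0)\|\le Ce^{-s_*/2}$ and $\|\sL g\|_{(m(0)+\sL)^{-1}}\le Ce^{-s_*/2}$. Now \eqref{lin} follows from \eqref{B2} and \eqref{B0}. \qed

\section{Exceptional regions}\label{sec:ind}

\subsection{The sequence of states}

Give each movable obstacle independent standard Gaussians $g_{a,0},g_{a,1},\dots$. The {\it data of level $k$} are the obstacles and the $g_{a,j}$ with $j<k$. They are i.i.d.\ over the cells. We now define the state of level $k$ on every torus with $L\ge L_k$. The rule is translation covariant and has range at most $b_k$. At level zero we take the initial state.

Suppose that level $k$ has been defined, and put $R=L_k$. The {\it window} of a cell is the cube of side $R$ centred at it. The cell is {\it bad} if the data in its window, placed on $\bT_R$, produce a state that is not $k$-good. The cell is {\it suspect} if the following holds for some grid of cubes of side $R$ and some union $Z$ of its cubes: after the data in $Z$ are resampled, the cell is bad with conditional probability greater than $\eta_k^{N/2}$. This property depends only on the data of level $k$ in the window.

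Let $d(x)$ be the distance to the set of suspect cells. Put $R_1=R^{200}$. Two further radii $R_2,R_3=R^{O(1)}$ will be fixed below. Define
\be\label{taper}
\phi^{(k+1)}_x=\phi^{(k)}_x\varphi_x\,1(d(x)\ge R_2),\qquad\varphi_x=\max\big\{R_3^{-1},\,e^{-(2R_2-d(x))_+/R^2}\big\}.
\ee
This determines the new reserves $r_a^{(k+1)}$. Each angle receives the increment $(r_a^{(k)}-r_a^{(k+1)})^{1/2}g_{a,k}$. Thus near a suspect cell all obstacles take their final positions, and the absorption is removed.

The variances are chosen before the Gaussians are seen. If at any level we release all remaining reserves, the total increments are therefore independent Gaussians of variance $u_0$, independent of the obstacles. The resulting {\it completed} Hamiltonian has the law of \eqref{H} on the torus.

Let $I_\lambda$ be the set of $E\in I$ with the following property for every $k\ge1$: the operator \eqref{H} on $\bT_{L_k}$ has an eigenvalue within $\eta_k^{2N}$ of $E$ with probability at most $\eta_k^{N+1}$. The expected number of eigenvalues near $I$ is at most $CL_k^3$. By Fubini's theorem and Markov's inequality,
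$$
|I\setminus I_\lambda|\le C\sum_{k\ge1}L_k^3\eta_k^{N-1}\longrightarrow0 .
$$

\begin{theorem}[Good states on all scales]\label{thm:ind}
Let $E\in I_\lambda$. There are matrices $\sa_k$ with $\|\sa_k-\sa_0\|\le C\delta_0\sa_0$ such that, for every $k$, the state of level $k$ on $\bT_{L_k}$ is $k$-good with probability at least $1-\eta_k^N$.
\end{theorem}

The case $k=0$ is Proposition \ref{prop:init}. For the rest of this section we assume the theorem up to level $k$ and work on $\bT_{L_{k+1}}$. We write $\eta=\eta_{k+1}$, $\delta=\delta_k$ and $b=b_k$. Since $A$ is large, every quantity $R^{O(1)}$ below is smaller than $b_{k+1}$.

\subsection{A torus without bad cells}

The {\it plain continuation} of the state of level $k$ is defined like the state of level $k+1$, but with $\phi$ unchanged. It is the endpoint of the flow of Section \ref{sec:flow}.

\begin{lemma}\label{lem:plain}
There is a deterministic matrix $\sa_{k+1}$, with $\|\sa_{k+1}-\sa_k\|\le C\delta\sa_0$, such that the following holds outside an event of negligible probability. If no cell is bad, then the plain continuation satisfies the conclusions of Proposition \ref{prop:flow}, and $\|\cD\|\le\delta^{5/3}$ for $\sa=\sa_{k+1}$.
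\end{lemma}

\pf Lemma \ref{lem:window} allows us to apply Proposition \ref{prop:flow}. If $x$ is not bad, let
$$
\sa(x)=\tfrac12\sum_{|y-x|\le R/10}p_{xy}\,(y-x)\otimes(y-x),
$$
computed in the window of $x$. If $x$ is bad, let $\sa(x)=0$. Define $\sa_{k+1}=\bE\,\sa(x)$. This field is stationary, is bounded by $R^2$, and has range of dependence $R$. By Hoeffding's inequality, its averages over blocks of side $R^5$ are within $1/R$ of $\sa_{k+1}$ w.o.p.

Suppose that $\|\nabla g\|\le C$ and $\|\nabla^2g\|\le C\eta^{1/2}$, and likewise for $g'$. Taylor expansion on the blocks then gives
\be\label{hom}
\cE_0(g',g)=\langle\nabla g',\sa_{k+1}\nabla g\rangle+O(C/R+R^{O(1)}\eta^{1/2}).
\ee
Apply this first to plane waves with wave vectors $2\pi e_i/L_{k+1}$ and $2\pi(e_i+e_j)/L_{k+1}$, in one configuration without bad cells. Such configurations have probability close to one. Comparison with the bound $\|\cD\|\le C\delta$ at level $k$ gives $\|\sa_{k+1}-\sa_k\|\le C\delta\sa_0$.

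The functions $g,g'$ in \eqref{lin} also qualify for \eqref{hom}, since $\sL g=\pi X-m(g-f)$ has norm at most $C\eta^{1/2}$. Therefore $\cD(\xi',\xi)=\langle\nabla g',(\sa_k-\sa_{k+1})\nabla g\rangle+O(C\delta^{7/4})$. By the resolvent identity for $(m+\sL)^{-1}$, the main term equals the change of $\cB^\circ$ when $\sa_k$ is replaced by $\sa_{k+1}$, up to $C\delta^2$. \qed

\subsection{Resampling}

A window meets at most eight cubes of a grid, and there are $R^3$ grids. By Markov's inequality,
\be\label{suspect}
{\bf P}(x\mbox{ is suspect})\le2^8R^3\eta_k^{N/2}\le\eta^2L_{k+1}^{-3}.
\ee
Disjoint windows are independent. Outside an event of probability $\eta^{2N}$, the suspect cells therefore lie within distance $R$ of at most $N$ cells. We assume this from now on. For $r\ge R$, the set $\{d\le r\}$ then has at most $Cr^3$ cells.

Fix a grid, and let $Z$ be the union of its cubes that meet the window of a suspect cell. Replace all data in $Z$ by an independent copy. A suspect cell has its whole window resampled, so it is now bad with probability at most $\eta_k^N$. Any other cell is bad with conditional probability at most $\eta_k^{N/2}$, by definition. Hence, given the original data, the new data have no bad cell with probability at least $1/2$. At the cost of a factor 2 in the probability of failure, we may assume that this is the case.

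For each fixed $Z$, the new data have the original law. The number of possible sets $Z$ is at most a fixed power of $1/\eta$. We may therefore also assume the conclusion of Lemma \ref{lem:plain} for the new data. We call their plain continuation the {\it reference state} and mark it by a superscript 0. The true state of level $k+1$ is marked by a superscript 1. At level $k$ the two states agree on $\{d\ge3R\}$. If no cell is suspect, they coincide and there is nothing more to prove.

We make two more reductions. On $\{d\le R_2/2\}$ the potential of $H^1$ is that of the completed Hamiltonian. Since $E\in I_\lambda$, outside an event of probability $\eta^{N+1}$ we have
\be\label{weg}
\|\psi\|\le\eta^{-2N}\|(H^1-E)\psi\|\qquad\mbox{for all $\psi\in H^2$ supported in }\{d\le R_2/2\}.
\ee
It thus suffices to show that the probability that \eqref{weg} holds while the true state is not good is negligible.

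Next, let $\nu=R^{-c_1}$ with a large absolute constant $c_1$. Consider the movable obstacles in those cells of $\{R^2\le d\le R_1\}$ that are active at level $k$. There are at most $R_1^4$ of them, and their last angle increments have variance at least $1/R$. In the true state only, add to each of these angles an extra increment $\nu g'_a/\lambda$, with new standard Gaussians $g'_a$. The Gaussian density of variance $r$ is at most $(r'/r)^{1/2}$ times that of variance $r'\ge r$. Hence the old conditional law of the true state is at most $(1+\nu^2R^2)^{R_1^4}\le2$ times the new one. At the cost of another factor 2, we may work with the extra increments. They are independent of the reference state, and $|g'_a|\le R^{1/2}$ w.o.p.

\subsection{Outgoing waves}

Until the end of this section, ``active'' refers to the reference state unless we say otherwise. Give the true state the self-energy $S^0$, restricted to its own active cells. Outside the suspect region, the two operators $\cH^1$ and $\cH^0$ differ by a sum $\sum U_x$ over the active cells with $3R\le d\le2R_2$. Here $U_x$ acts on $Q_x$, and w.o.p.
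$$
\|U_x\|\le\eta^{1/3}+\nu R\,1(d(x)\le R_1).
$$
Put $\cH^2=\cH^0+\sum U_x$. This operator agrees with $\cH^1$ on functions supported in $\{d\ge4R\}$. Let $\cZ=\{d\le\eta^{-1/1000}\}$ and
$$
\kappa_x=\max_{d(y)\le4R_1}|M^0_{xy}|+\eta^{1/8}\max_{y\in\cZ}|M^0_{xy}| .
$$
By \eqref{row}, \eqref{out} and \eqref{decay}, we have $\theta^0\le\eta^{1/6}$ and
\be\label{kappa}
\kappa_x\le3R,\qquad\sum_x\eta^0_x\kappa_x^2\le R^{O(1)},\qquad\sum_x\eta_x^0\kappa_x^4\le R^{O(1)}\eta^{1/6}.
\ee
The Neumann series for $M^2=(\cH^2)^{-1}$ converges and gives, in trace norm,
\be\label{M2}
\|M^2_{xy}-M^0_{xy}\|_1\le\nu R_1^4\,\kappa_x\kappa_y .
\ee

Let $\cR$ be the union of the active cubes with $2R_1\le d\le4R_1$. The next lemma says that a wave coming from the suspect region cannot be large on $\cR$ unless it carries flux.

\begin{lemma}\label{lem:flux}
W.o.p.\ with respect to $g'$, the following holds whenever \eqref{weg} holds. If $\psi\in H^2$ and $h=\cH^1\psi$ is supported in $\cR$, then
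$$
\|\psi\|_{L^2(\cR)}\le\nu^{-3}\big(\|h\|+\|(\Gamma^1)^{1/2}\psi\|\big).
$$
\end{lemma}

\pf In this proof the exponents $O(1)$ do not depend on $c_1$, $R_2$ or $R_3$. Suppose that $\|\psi\|_{L^2(\cR)}=1$ and that both norms on the right are at most $\nu^3$.

{\it Step 1. Reduction to finite dimension.} Apply \eqref{weg} to a cutoff of $\psi$ at $d=3R_1$. This gives $\|\psi\|_{L^2(d\le2R_1)}\le C\eta^{-2N}$. Let $\chi$ be a cutoff to $\{d\ge5R\}$. Then
\be\label{rep}
\chi\psi=M^2([H_0,\chi]\psi+h).
\ee
By (R2) and elliptic regularity, $[H_0,\chi]\psi$ has norm at most $C\eta^{-2N}$ in $H^{n_0}$. Approximate it on each cell by polynomials of degree $R$. The error is at most $CR^{-n_0}\eta^{-2N}\le\nu^3$. Hence $[H_0,\chi]\psi$ is within $\nu^3$ of a space $\cal V$ that does not depend on $g'$ and has dimension at most $n=R^7$.

{\it Step 2. Many obstacles see the wave.} Let $r\le R_1/2$ be a positive multiple of $R^{181}$. Using \eqref{rep} with a cutoff at $d=r$, we get
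$$
1\le R_1^4\big(\|\phi^0\psi\|_{L^2(|d-r|\le R)}+\nu^3\big).
$$
Let $\chi_r$ be the adapted version of $e^{-|d-r|/R}$, cut off at $|d-r|=R^2$. Apply (R3) for the reference state to $\chi_r\psi$. The cutoff error is negligible, by the exponential weight and Step 1. The other commutators and $H^1-H^0$ are absorbed on the left side. Thus
$$
R_1^{-8}/C\le\|\phi^0\chi_r\psi\|^2\le C\sum_x(\phi^0_x)^2\chi_r(x)^2\sum_{a\in x}(w_a\psi,\varrho^0w_a\psi).
$$
Discard the terms in which the scalar product is less than $\|1_x\psi\|^2/C'$, with $C'$ large. At least half of the sum remains. We thus find an active cell $x$ with $|d(x)-r|\le2R^2$ and an obstacle $a\in x$ such that
\be\label{see}
(w_a\psi,\varrho^0w_a\psi)\ge\|1_x\psi\|^2/C,\qquad R_1^{-6}\le\|1_x\psi\|\le C\eta^{-2N}.
\ee
There are at least $R^{18}$ values of $r$. By the pigeonhole principle, there are a set $J$ of $10n$ such obstacles and a number $\sigma\ge R_1^{-6}$ such that $\sigma\le\|1_x\psi\|\le2\sigma$ for all their cells. These cells are at least $R^{180}$ apart.

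{\it Step 3. A small ball estimate.} Fix $J$ and condition on the $g'_a$ with $a\notin J$. Let $M^J$ be $M^2$ with $g'_a=0$ for $a\in J$. Expand the potential to first order in these variables. By \eqref{rep} there is $\Psi\in M^J{\cal V}$ with
$$
\chi\psi/\sigma=\Psi-\nu\sum_{a\in J}g'_aM^Jw^0_a\psi/\sigma+M^Jh',
$$
where $h'$ is supported in active cubes with $d\le4R_1$ and $\|h'\|\le\nu^2R^{O(1)}$. In particular, $\psi/\sigma=\Psi+O(\nu R^{O(1)})$ on the cubes of $J$. Apply $(\Gamma^1)^{1/2}$ to the identity and divide by $\nu$. We obtain
\be\label{ball}
{\rm dist}\Big(\sum_{a\in J}g'_a\,y_a,\ (\Gamma^1)^{1/2}M^J{\cal V}\Big)\le\nu R^{O(1)},\qquad y_a=(\Gamma^1)^{1/2}M^Jw^0_a\Psi .
\ee

By \eqref{M2} and the Ward identity,
$$
(y_a,y_{a'})=(w^0_a\Psi,\im M^0\,w^0_{a'}\Psi)+O(\nu R^{O(1)}).
$$
The diagonal entries are at least $1/C$, by \eqref{see} and $\varpi^0\le3\delta_0$. The other entries are at most $CR^{-8}$, by \eqref{decay}. Since $|J|=10R^7$, this Gram matrix is bounded below by $1/C$.

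For a fixed $\Psi$ with this last property, project $\sum g'_ay_a$ onto the orthogonal complement of the space in \eqref{ball}. That space has real dimension at most $2n$. The resulting real linear function of $g'$ therefore has at least $8n$ singular values above $1/C$. Hence \eqref{ball} has probability at most $(\nu R^{O(1)})^{8n}$.

We finish with a net argument of the kind used for rectangular random matrices \cite{RV}. The vectors $y_a$ depend only on the restriction of $\Psi$ to the cubes of $J$. These restrictions lie in a ball of radius $R^4$ in a space of real dimension at most $2n$. Those that have the Gram property admit a $\nu$-net of size $(R^{O(1)}/\nu)^{2n}$, and passing to the net preserves \eqref{ball}. There are at most $R_1^{40n}$ sets $J$. The total probability is at most $(\nu^6R^{O(1)})^n$, which is negligible if $c_1$ is large. \qed

\subsection{Completion of the induction}

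{\it Step 1. The true resolvent.} If $\cH^1\psi=0$, then $(\Gamma^1)^{1/2}\psi=0$, so $\psi$ vanishes on $\cR$ by Lemma \ref{lem:flux}. Cut $\psi$ at $d=3R_1$. The inner part vanishes by \eqref{weg}, and the outer part vanishes because $\cH^2$ is invertible. Thus $M^1$ exists. Since $\|(\Gamma^1)^{1/2}\psi\|^2\le|(h,\psi)|$, the lemma also gives $\|1_\cR M^11_\cR\|\le4\nu^{-6}$.

Let $\chi$ be a cutoff to $\{d\ge3R_1\}$. Then $\chi M^1=M^2\chi+M^2[H_0,\chi]M^1$. For active $y$ with $d(y)\ge4R_1$, this identity gives $|1_yM^11_\cR|\le R^{O(1)}\kappa_y$. We transpose this bound and use the identity again. Together with \eqref{M2}, we find
\be\label{M1}
\|M^1_{xy}-M^0_{xy}\|_1\le K\kappa_x\kappa_y\qquad\mbox{for }d(x),d(y)\ge4R_1 ,
\ee
where $K=R^{O(1)}$ does not depend on $R_2$ or $R_3$. We now fix $R_2=(KR_1)^{20}$. By \eqref{decay},
\be\label{small}
K\kappa_x^2\le1/R\quad\mbox{if }d(x)\ge R_2,\qquad K\kappa_x^2\le\eta^{2\gamma}\quad\mbox{if }x\notin\cZ .
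\ee

{\it Step 2. Regularity.} Condition (R2) is inherited from the reference state. The new clusters have diameter at most $CR_2$, and $\phi^1\ge1/(CbR_3)$ on $\Omega^1$. The ratio of adjacent weights is at most $\exp\sum_jL_j^{-2}\le2$. This proves (R1).

For (R3), let $h=(H^1-E)\psi$ be supported in $\Omega^1$. Let $\cR'$ be the union of the active cubes with $4R_1\le d\le R_2+5$. We first show that
\be\label{edge}
\|\psi\|_{L^2(\cR')}\le K'(\|\phi^1\psi\|+\|h\|),
\ee
where $K'=R^{O(1)}$ does not depend on $R_3$. For $g\in L^2(\cR')$, \eqref{M1} bounds $M^1g$ by $R^{O(1)}\|g\|$ on the active cubes with $4R_1\le d\le7R_2$. Apply the reference inequality (R3) to a cutoff of $M^1g$ to $\{5R_1\le d\le6R_2\}$. This extends the bound to $\Omega^1\cap\{d\le5R_2\}$. If $\chi'$ is a cutoff to $\{d\le4R_2\}$, then
$$
\chi'\psi=M^1\big(\chi'h-\Sigma^1\chi'\psi+[H_0,\chi']\psi\big).
$$
The source is supported in $\Omega^1\cap\{d\le5R_2\}$ and has norm at most $C(\|\phi^1\psi\|+\|h\|)$. Now \eqref{edge} follows by transposition.

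Let $\wt\varphi$ be the adapted version of $\varphi$ in \eqref{taper}, and let $\chi$ be a cutoff to $\{d\ge5R_1\}$. Then $\wt\varphi/\varphi=1+O(1/R)$, and $\wt\varphi=1/R_3$ on $\cR'$. Apply the reference inequality (R3) to $\chi\wt\varphi\psi$. The commutator with $\chi$ and the terms of $\cN^0$ that are missing from $\cN^1$ are supported in $\cR'$. Hence
$$
\|\phi^1\psi\|\le(1+\alpha_k+C\delta^2)\Lambda\,\cN^1(\psi)+Cb\|h\|+R^{-1/2}\|\phi^1\psi\|+CbR_3^{-1}\|\psi\|_{L^2(\cR')}.
$$
We fix $R_3=K'R$ and insert \eqref{edge}. This shows that the true state is $(\alpha_{k+1},b_{k+1})$-regular.

{\it Step 3. The residual.} For the cells $x\in\cZ$ that are active in the true state, replace $S_x$ by $\cS_xM^1_{xx}$. This perturbs $\cH^1$ by at most $C\eta$ on at most $C\eta^{-3/1000}$ cubes. By the Neumann series, $M^1_{xy}$ changes by at most $\eta^{1/2}\kappa_x\kappa_y$ in trace norm. We keep the notation $M^1$. Then \eqref{M1} holds with $2K$, and \eqref{kappa} and \eqref{small} give
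$$
\varpi^1\le\alpha_k+C\delta^2,\qquad\theta^1\le R^{O(1)}\eta^{1/6},\qquad\mbox{residual}\le C\eta^{2\gamma}.
$$

{\it Step 4. The two forms.} We compare both states using the weights $\eta^0_x\ge\eta^1_x$. The blocks of the differences of $\cT$ and of $\cT^+$ are bounded by $4K\kappa_x\kappa_y|M^0_{xy}|+4K^2\kappa_x^2\kappa_y^2$. By \eqref{row} and \eqref{kappa}, the norm of this kernel in $\ell^2(\eta^0_x\eta^0_y)$ is at most $R^{O(1)}\eta^{1/12}$. This bounds both differences.

In $\cD^1$ we may replace $(f,X)$ by $(f^\sharp,X+\Gamma^1_{f^\flat})$, by \eqref{D}. It therefore suffices to consider pairs with $\|\xi\|\le C$ and $\|f\|_\infty\le C\eta^{1/6}$. Every remaining term of the difference of the two expressions \eqref{B2} contains a factor $f_x-f_y$ or $f'_x-f'_y$. It also contains either $M^1-M^0$ or $\Gamma^1-\Gamma^0$, and the latter is supported in $\cZ$. We have $|\bM^1-\bM^0|\le R^{O(1)}$ on the true active cells, by \eqref{kappa}, and $|1_\cZ\bM^0|\le1$. Attach the factor $f_x-f_y$ or $f'_x-f'_y$ to this matrix. The other matrix has Hilbert--Schmidt norm at most $R^{O(1)}$, by \eqref{factors} and \eqref{kappa}. These terms are therefore at most $R^{O(1)}\eta^{1/6}$.

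Finally, $\pi$ changes by a relative amount $C/R$. So does $m$, except on $\{d\le2R_2\}$, where it changes by at most $C\eta$. By the last bound in \eqref{sob}, the forms $m^1+\sL$ and $m^0+\sL$ agree up to a factor $1+O(C/R)$. Thus $\cB^\circ$ changes by at most $C/R$.

Altogether $\|\cT^+\|+\|\cD\|\le C\delta^{5/3}$ for the true state. Lemma \ref{lem:dyson} at level $k+1$ now gives a self-consistent self-energy, and it changes $\varpi$, $\theta^{1/4}$, $\cT^+$ and $\cD$ by at most $\eta^\gamma$. The true state is therefore $(k+1)$-good. The total probability of failure is $\eta^{N+1}+\eta^{2N}$ plus a negligible term, which is less than $\eta^N$. This completes the proof of Theorem \ref{thm:ind}. \qed

\section{Proof of Theorem \ref{thm:res}}\label{sec:res}

Let $L$ be the least power of two above $\om^{-4}$. Outside an event whose probability is smaller than any power of $\om$, the potential on $\bT_L$ is bounded by $\om^{-1/10}$. Conjugation by an exponential then shows that the resolvent on $\bT_L$ is smaller than any power of $\om$ beyond distance $\om^{-2}$. By the cutoff identity used for Lemma \ref{lem:apriori}(ii), we may replace $\bR^3$ by $\bT_L$, and $q$ by the nearest vector of the dual lattice. From now on $\tau=\bE\,\tr/|\bT_L|$.

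If $\om\ge\lambda^{2+2\beta}$, then \eqref{pole} follows from \eqref{boltz} and Lemma \ref{lem:hydro}. Otherwise choose $k\ge0$ with $\eta_{k+1}u_{k+1}\le\om<\eta_ku_k$. Let $E\in I_\lambda$, and consider the state of level $k$ on $\bT_L$. Let $H$ be its completed Hamiltonian, and define
$$
\Phi^2=\frac18\sum_{x\ {\rm active}}\phi_x^21_x,\qquad G_{s,s'}=\big(H-E-is\Phi^2-is'(1-\Phi^2)\big)^{-1}.
$$
Then $0\le\Phi\le1$, and $\Phi=1$ away from the clusters. The resolvent that we want is $G=G_{\om,\om}$.

\subsection{Scalar absorption on the active set}

\begin{lemma}\label{lem:scalar}
Let $s\in[\lambda\om,\om]$. There are an event of probability $1-o(1)$ and an operator $\wt M$ such that, on this event, $s|\wt M1_\Box|^2\le C$ for every cell, and
\begin{gather}
s\,|\Phi G_{s,0}\Phi-\wt M|^2=o(|\bT_L|),\label{sc1}\\
\frac{s}{|\bT_L|}\tr\big(h'(P)\wt M_q^*h(P)\wt M\big)=\frac{2s\,\rho\,\langle h'\rangle_E\langle h\rangle_E}{2s+\lambda^{-2}D_Eq^2}+o(1).\label{sc2}
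\end{gather}
The errors are uniform in $s$ and in $E\in I_\lambda$.
\end{lemma}

\pf By Theorem \ref{thm:ind} and Lemma \ref{lem:window}, the state is almost $k$-good with probability $1-o(1)$. For an obstacle without reserve, $\tr(\varrho^0w_aG^0w_a)$ is a constant times $v_a^2$, by Euclidean invariance. Define $\Theta_*$ by $\bE\sum_{a\in x}\tr(\varrho^0w_aG^0w_a)=\Theta_*\rho\Lambda^3$. Put $\eta=s/\im\Theta_*$ and $\zeta=\eta\Theta_*$.

Increase the absorption parameter from $\eta_k$ to $\eta_k+\eta$ without changing the reserves, and add the fixed potential ${\rm Re}\,\zeta\,\Phi^2$. Both are block diagonal perturbations of relative size $Cu_k$. By the proof of Lemma \ref{lem:dyson}, the bounds for an almost good state persist. Now run the flow until the absorption parameter equals $\eta$. At this time the reserves are exactly exhausted. Equation \eqref{dH} is unchanged, so Proposition \ref{prop:flow} applies. We obtain
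$$
M=(H+{\rm Re}\,\zeta\,\Phi^2-E-\Sigma)^{-1},\qquad\varpi+\|\cT^+\|+\|\cD\|\le C\delta_0 .
$$
Put $\wt M=\Phi M\Phi$. The bound on $|\wt M1_\Box|$ follows from Lemma \ref{lem:apriori}(i).

By \eqref{suspect}, a given cell is within distance 10 of a cluster with probability at most $\lambda$. The field $\phi$ has range of dependence at most $2b_k$. Hence, w.o.p., the averages of $\eta_x/\eta$ and of $(\eta_x/\eta)\sum_{a\in x}v_a^2$ over all blocks of side about $\eta_k^{-1/4}$ are within $\lambda^{1/4}$ of their expectations for $\phi\equiv1$. The fraction of cells near clusters in each block is at most $\lambda^{1/4}$. By \eqref{avg},
\be\label{mbar}
m+\sL=(1+O(C\delta_0))\,(s\rho\Lambda^3+\sa_0\nabla^*\nabla)
\ee
as quadratic forms.

To prove \eqref{sc2}, cut the kernels $e^{iq\cdot z}h(P)$ and $h'(P)e^{-iq\cdot z}$ into pieces indexed by cells. The pieces near clusters contribute $o(1)$, by the bound on $|\wt M1_\Box|$. The other pieces form families $X$ and $X'$, with $(\pi X)_x=\rho\Lambda^3\langle h\rangle_Ee^{i\Lambda q\cdot x}+O(C\delta_0)$ and similarly for $X'$. Replace $\cT$ by $\cT^\circ$, and use \eqref{mbar} and \eqref{a0}. This gives \eqref{sc2}.

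For \eqref{sc1}, put $\Sigma'=\Sigma-\zeta\Phi^2$. We can write $\Sigma'=\Phi Y\Phi$ with $\|Y\|\le C\eta$. The operator $\wt G=\Phi G_{s,0}\Phi$ exists by unique continuation and has norm at most $1/s$. Two applications of the resolvent identity give
$$
\wt G-\wt M=-(1-\wt GY)\,\Phi M\Sigma'M\Phi .
$$
Apply \eqref{obs} with $\varphi=1$ on both sides of the last product. We get
$$
\eta^2|\wt G-\wt M|^2\le C|\Gamma^{1/2}M\Sigma'M\Gamma^{1/2}|^2+Cb^2\eta^3L^3 .
$$
In $\Sigma'$, replace each $1_x$ by $\Pi_x$ with $n=\lceil\delta_0^{-1/5}\rceil$. By \eqref{row}, this costs at most $Cn^{-2}\eta L^3$. The resulting operator is the sum of the family $X_x=\eta_x(S_x-\Theta_*\Pi_x/8)$, and $\|X\|^2\le Cn^3\eta L^3$.

By the Ward identity, the main term is now $\tr(\im M\,X\,\im M\,X^*)$. This is a combination of values of $\cT$, $\cT^+$ and their complex conjugates on $X$ and $\bar X$. It is at most $C\delta_0n^3\eta L^3+C\|\pi X\|^2_{(m+\sL)^{-1}}$. Finally,
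$$
(\pi X)_x=\eta_x\Big[\sum_{a\in x}\tr(\varrho^0w_aG^0w_a)-\Theta_*\rho\Lambda^3+O(C/n)\Big].
$$
By the choice of $\Theta_*$, the block averages of $\pi X/\eta$ are at most $C/n$. Hence \eqref{avg} with $f'=1$ and \eqref{mbar} give $\|\pi X\|^2_{(m+\sL)^{-1}}\le Cn^{-2}\eta L^3$. This proves \eqref{sc1}. \qed

\subsection{Absorption in the clusters}

Take $q=0$ in Lemma \ref{lem:scalar}, and choose $h=h'$ bounded by one and close to one on the energy shells of $I$. This shows that $s|\wt M|^2\ge(\rho-o(1))|\bT_L|$. By \eqref{sc1} and the Ward identity,
\be\label{lower}
\tr(\Phi^2\,\im G_{s,0})=s|\Phi G_{s,0}\Phi|^2\ge(\rho-o(1))|\bT_L|
\ee
with probability $1-o(1)$.

For $s,s'>0$ define the nonnegative functions
$$
n_1(s,s')=\tr(\Phi^2\,\im G_{s,s'}),\qquad n_2(s,s')=\tr((1-\Phi^2)\,\im G_{s,s'}).
$$
Cyclicity of the trace gives $\partial_{s'}n_1=\partial_sn_2$. Integrate the closed form $n_1\rd s+n_2\rd s'$ around the triangle with vertices $(\epsilon,\epsilon)$, $(\om,\epsilon)$ and $(\om,\om)$. Let $\epsilon\to0$, and use Fatou's lemma and \eqref{lower}. We obtain
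\be\label{excess}
0\le\frac{1}{\om|\bT_L|}\,\bE\int_0^\om n_2(\om,s')\rd s'\le\Xi(E)+o(1),
\ee
where
$$
\Xi(E)=\frac1\om\int_0^\om\tau\big(\im(H-E-is)^{-1}\big)\rd s-\rho(E).
$$
The function $\Xi$ depends only on the law of the original operator. The convergence of the density of states gives $\int_I\Xi\to0$. By \eqref{excess}, $\Xi\ge-o(1)$ on $I_\lambda$, and $\Xi\ge-\rho$ everywhere. Therefore $\Xi\to0$ in $L^1(I)$.

The derivative of $\om\Phi G_{\om,s'}\Phi$ with respect to $s'$ is $i\om\Phi G_{\om,s'}(1-\Phi^2)G_{\om,s'}\Phi$. By the symmetry of the kernel and the Ward identity, its trace norm is at most $n_2(\om,s')$. The operator $\om\Phi(G-G_{\om,0})\Phi$ has norm at most 2. Hence
$$
\om|\Phi(G-G_{\om,0})\Phi|^2\le\frac2\om\int_0^\om n_2(\om,s')\rd s' .
$$
Let $\wt M$ be the operator of Lemma \ref{lem:scalar} for $s=\om$, and let $G'=\Phi G\Phi$. Set both equal to zero outside the event of the lemma and for $E\notin I_\lambda$. We have shown that, up to errors that tend to zero in $L^1(I)$,
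$$
\om\|G'-\wt M\|_\tau^2=0,\qquad\om\|G'\|_\tau^2\ge\rho .
$$

The kernel of $G'$ is that of $G$ multiplied by a function with values in $[0,1]$. Therefore
$$
\om\|G-G'\|_\tau^2\le\om\|G\|_\tau^2-\om\|G'\|_\tau^2=\tau(\im G)-\om\|G'\|_\tau^2 .
$$
Since $\int_I\tau(\im G)\rd E\to\int_I\rho\,\rd E$, it follows that $\om\|G-\wt M\|_\tau^2$ is bounded by a function that tends to zero in $L^1(I)$. Now \eqref{pole} follows from \eqref{sc2} and the Schwarz inequality. For \eqref{ui}, we use
$$
\tr(1_\Box\im G\,1_\Box)=\om|G1_\Box|^2\le C+2\om|(G-\wt M)1_\Box|^2
$$
and average over the cells. This completes the proof of Theorem \ref{thm:res}. \qed

\end{document}
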